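\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\Aff}{\mathbb A}
\newcommand{\mm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Com}{\mathcal C}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\en}{\operatorname{end}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}

\title[Quadric sections and the Hilbert scheme of points]{Quadric sections,
ideals of general forms and the Hilbert scheme of points in three-space}
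\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H^d$ be the Hilbert scheme of $d$ points in complex affine three-space.
It has been known since the 1970's that $H^d$ is reducible for large $d$ and
that its dimension has order $d^{4/3}$. The leading constant has remained
unknown, and no component other than the smoothable one has been identified.
Our first result is that $\dim H^d=(3d/4)^{4/3}+O(d)$. Our second result
describes infinitely many non-smoothable components. The general member of each
is supported at one point, and its tangent cone is defined by general forms of
two consecutive degrees. Both results come from cutting an Artinian algebra
into layers by the powers of a quadric, and then using what is known about
modules over the quadric surface.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $R=\CC[x,y,z]$ and let $\mm=(x,y,z)$. We write $H^d$ for the Hilbert scheme
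that parameterizes ideals $I\subset R$ with $\dim_\CC R/I=d$. The ideals of $d$
distinct points are dense in a component of dimension $3d$, called the
{\em smoothable component}. A component is {\em elementary} if each of its
members is supported at a single point. For the plane, Fogarty \cite{fogarty}
showed that the smoothable component is the whole Hilbert scheme. Iarrobino
\cite{iarrobino72} discovered that this fails in three variables, by exhibiting
families of dimension greater than $3d$. Two questions have been open since
then, and we begin by recalling what is known about them.

The first is to find the dimension of $H^d$. Iarrobino's families have dimension
asymptotic to $(3d/4)^{4/3}\approx 0.68\,d^{4/3}$. Brian\c con and Iarrobino
\cite{BI} proved an upper bound with the same exponent and a much larger
constant. Ramkumar and Sammartano \cite{RS} lowered the constant to about $3.64$
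by studying tangent spaces. Mackenzie and Rezaee \cite{MR} then proved that
$\mm^k$ has the largest tangent space among ideals of its colength, which gives
about $2.73$. This is four times the lower bound, and it is the best that a
uniform bound on tangent spaces can give.

The second question is to describe even one component of some $H^d$ other than
the smoothable one. This is Problem VII in the list of Jelisiejew
\cite{problems}, and it is recorded as open in the recent paper of \v Sivic
\cite{sivic}. Such components exist for $d\geq78$ \cite{iarrobino84}, and many
families too large to be smoothable have been found among the {\em 2-step
ideals} of Giovenzana, Giovenzana, Graffeo and Lella \cite{GGGL}. None of these
families has been shown to fill a component. In four or more variables many
components are known, mostly because one can find points with a small tangent
space (cf.\ \cite{IE}, \cite{elementary}). The known candidates in three
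variables have tangent spaces that are too large for this.

In this paper we answer the first question up to an error linear in $d$, and we
answer the second. Our method resembles a device that Migliore and Mir\'o-Roig
used for the Weak Lefschetz property (\cite{MMR}, Propositions 4.3 and 6.1).
They pass to a section, where the results known in one dimension less apply,
and they recover the desired information from the way a form acts there by
multiplication. Their sections are linear. We cut with a quadric $q$, and we
keep all the layers $q^jA/q^{j+1}A$ of the algebra $A$ rather than only the
first. Multiplication by $q$ then survives as an endomorphism of a module over
the surface $q=0$. Modules over a pair of planes or over a quadric cone have
very few moduli, by theorems of Gelfand and Ponomarev \cite{GP} and of Lusztig
\cite{lusztig}. So the problem becomes one of counting endomorphisms, and
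tangent spaces play no role.

Section \ref{quadric section} makes this reduction precise (Proposition
\ref{reduction}). In Section \ref{dimension section} we apply it with $q=xy$
and prove that, for every $d\geq1$,
\[
(3d/4)^{4/3}-5d\ \leq\ \dim H^d\ \leq\ (3d/4)^{4/3}+3d
\]
(Theorem \ref{dimension theorem}). Thus Iarrobino's families are asymptotically
as large as possible.

Section \ref{cone section} contains the facts that we need about the cone
$xz=y^2$. In Section \ref{component section} we use them to make the count exact
for certain 2-step ideals (Theorem \ref{component theorem}). For $m\geq82$ and
$7m\leq p\leq m^2/4$ we obtain an elementary component whose general member has
tangent cone defined by $p$ general forms of degree $2m-1$ and $(m+1)^2-2p$
general forms of degree $2m$. As a consequence, for every large $d$ we can name
a component of $H^d$ whose dimension is within $O(d)$ of the maximum.


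\section{A remark about modules annihilated by a quadric} \label{quadric section}

Let $\Com_d$ be the variety of triples of commuting $d\times d$ matrices. We
regard its points as $R$-module structures on $\CC^d$. For modules of finite
length we put
\[
\hom(M,N)=\dim_\CC\Hom_R(M,N),\qquad \en(M)=\hom(M,M).
\]
These numbers are upper semicontinuous in families.

Let $Z\subset H^d$ be an irreducible closed subset. Let
$\tilde Z\subset\Com_d$ be the closure of the set of modules isomorphic to $R/I$
for some $I\in Z$. Such modules, each with a chosen generator, form a principal
$\GL_d$-bundle over $Z$, and the generators of a given module form an open
subset of $\CC^d$. Hence $\tilde Z$ is irreducible and
\begin{equation} \label{tilde}
\dim\tilde Z=\dim Z+d^2-d.
\end{equation}
The following statement underlies the whole paper. Its proof is a deformation
to the normal cone.

\begin{proposition} \label{reduction}
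Let $q$ be a quadratic form and let $M\in\tilde Z$ satisfy $qM=0$. Then there is
an irreducible closed subset $B\subset\Com_d$ containing $M$ such that $q$ acts
as a scalar on every member of $B$, and such that for a general $M'\in B$
\[
\dim Z\ \leq\ d-1+(\dim B-d^2)+\en(M').
\]
\end{proposition}

\begin{proof}
For $X\in\Com_d$ let $q_0(X)$ be the traceless part of the matrix $q(X)$. Let
$Y$ be the closure in $\tilde Z\times\mathfrak{sl}_d\times\CC$ of
\[
\{(X,\ \epsilon^{-1}q_0(X),\ \epsilon)\ :\ X\in\tilde Z,\ \epsilon\neq0\}.
\]
Then $Y$ is irreducible of dimension $\dim\tilde Z+1$, and it contains
$(M,0,0)$. For every $(X,W,\epsilon)\in Y$ we have $q_0(X)=\epsilon W$, and $W$
commutes with the three matrices of $X$, since these are closed conditions.

Let $Y_0$ be a component of $Y\cap\{\epsilon=0\}$ through $(M,0,0)$. By the
principal ideal theorem, $\dim Y_0=\dim\tilde Z$. Let $B$ be the closure of the
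image of $Y_0$ in $\Com_d$. Then $q_0$ vanishes on $B$, and the fiber of $Y_0$
over $M'$ consists of traceless endomorphisms of $M'$. Therefore
$\dim\tilde Z\leq\dim B+\en(M')-1$, and we conclude by (\ref{tilde}).
\end{proof}

We first take $q=xy$. Gelfand and Ponomarev \cite{GP} classified the
indecomposable finite dimensional modules over $\CC[x,y]/(xy)$ on which $x$ and
$y$ are nilpotent (the string and band modules). We need only the following
consequence: in each dimension they fall, up to isomorphism, into finitely many
algebraic families, each depending on at most one parameter.

\begin{corollary} \label{two planes}
Let $Z\subset H^d$ be irreducible and closed, let $I\in Z$, and let $A=R/I$. Put
$\gr_{xy}A=\bigoplus_{j\geq0}(xy)^jA/(xy)^{j+1}A$. Then
\[
\dim Z\ \leq\ 2d+\en(\gr_{xy}A).
\]
\end{corollary}

\begin{proof}
A module degenerates to the associated graded module of any filtration by
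submodules, so $M=\gr_{xy}A$ lies in $\tilde Z$. In Proposition \ref{reduction}
we have $\en(M')\leq\en(M)$. It thus suffices to show that the locus in $\Com_d$
where $xy$ is a scalar has dimension at most $d^2+d+1$.

An indecomposable module of finite length on a plane curve $xy=\gamma$ is either
one of the modules of Gelfand and Ponomarev, or it is supported at a smooth
point. In the second case it is determined by that point and its length. So, up
to conjugation, the commuting pairs of $d\times d$ matrices with scalar product
are covered by finitely many families with at most $d+1$ parameters: one for
$\gamma$ and one for each summand. Subdivide these families so that on each of
them the centralizer of the pair has constant dimension, say $e$. The conjugates
of the pairs in such a family form a set of dimension at most $d+1+d^2-e$, and
the third matrix contributes $e$ more.
\end{proof}


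\section{The dimension of the Hilbert scheme of points in three-space}
\label{dimension section}

We will apply Corollary \ref{two planes} to a Borel-fixed ideal. The estimate
that we need rests on a lemma about plane diagrams. We write
$\NN=\{0,1,2,\dots\}$ and $u_+=\max\{u,0\}$.

\begin{lemma} \label{diagram}
Let $\Lambda\subset\NN^2$ be a finite set that is closed under decreasing either
coordinate, and under $(a,c)\mapsto(a-1,c+1)$ for $a\geq1$. Assume that
$(n,n)\in\Lambda$. Let $\Phi_i$ be the set of $v\in\NN^2$ for which there is a
point $P\in\NN^2\setminus\Lambda$, with both coordinates at least $i$, such that
$P+v-(i,i)\in\Lambda$. Then
\[
\sum_{i=1}^n|\Phi_i|\ \geq\ \sum_{i=1}^n i(2i+1).
\]
\end{lemma}

\begin{proof}
Let $\alpha(c)=|\{a:(a,c)\in\Lambda\}|$ and $\beta(a)=|\{c:(a,c)\in\Lambda\}|$
be the lengths of the rows and columns. By hypothesis
$\alpha(c)-\alpha(c+1)\in\{0,1\}$, and $\beta$ is strictly decreasing until it
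reaches zero. Deleting the bottom row of $\Lambda$ and moving the rest down can
only shrink the sets $\Phi_i$, so we may assume that $\beta(n)=n+1$. Then
$\alpha(n)=n+1$, $\alpha(n+1)=n$, and
\begin{equation} \label{slopes}
n+1\ \leq\ \alpha(i)\ \leq\ 2n+1-i\ \leq\ \beta(i)\qquad\hbox{for }i\leq n.
\end{equation}
Call $c$ {\em flat} if $\alpha(c)=\alpha(c+1)>0$.

Fix $1\leq s\leq i\leq n$. Taking $P=(\alpha(i),i)$, we see that the number of
points of $\Phi_i$ with first coordinate $i-s$ is at least
\[
\beta(\alpha(i)-s)=i+s+|\{c\hbox{ flat}:\ c\geq i,\ \alpha(c)>\alpha(i)-s\}|.
\]
Next take $P=(i,\beta(i))$, and note that $\alpha(\beta(i))=i$. The number of
points of $\Phi_i$ with first coordinate at least $i$ and second coordinate
$i-s$ is at least
\[
\alpha(\beta(i)-s)-i=s-|\{c\hbox{ flat}:\ \beta(i)-s\leq c<\beta(i)\}|.
\]
No point has been counted twice. Summing over $s$ and $i$ gives
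\[
\sum_{i=1}^n|\Phi_i|\ \geq\ \sum_{i=1}^n i(2i+1)+\sum_{c\ {\rm flat}}(g_c-l_c),
\]
where
\[
g_c=\sum_{i=1}^{\min\{c,n\}}\bigl(i-\alpha(i)+\alpha(c)\bigr)_+,\qquad
l_c=\sum_{i=1}^{\min\{\alpha(c)-1,n\}}\bigl(i-\beta(i)+c+1\bigr)_+ .
\]
We claim that $g_c\geq l_c$ for every flat $c$. Put
$\sigma(u)=\sum_{j\geq0}(u-2j)_+$. Since $n$ is not flat, there are two cases.

\medskip

\noindent{\bf Case 1.} Suppose that $c<n$. For $i\leq c$ we have
$\alpha(i)\leq\alpha(c)+c-i$, so $g_c\geq\sum_{i=1}^c(2i-c)_+=\sigma(c)$. By
(\ref{slopes}) we have $l_c\leq\sum_{i\leq n}(2i-2n+c)_+=\sigma(c)$.

\medskip

\noindent{\bf Case 2.} Suppose that $c>n$, and put $u=\alpha(c)\leq n$. By
(\ref{slopes}) we have
$g_c\geq\sum_{i=1}^n(2i-2n-1+u)_+=\sigma(u-1)$. Since $c$ is flat,
$\beta(u-1)\geq c+2$, and hence $\beta(i)\geq c+1+u-i$ for $i\leq u-1$. It
follows that $l_c\leq\sum_{i\leq u-1}(2i-u)_+=\sigma(u-2)$.
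\end{proof}

Let $I\in H^d$ be a monomial ideal and let
$\Omega=\{(a,b,c):x^ay^bz^c\notin I\}$. Recall that $I$ is Borel-fixed exactly
when $\Omega$ is closed under the two moves
\begin{equation} \label{moves}
(a,b,c)\mapsto(a-1,b+1,c),\qquad (a,b,c)\mapsto(a,b-1,c+1),
\end{equation}
whenever the result lies in $\NN^3$.

\begin{proposition} \label{borel}
Let $I\in H^d$ be Borel-fixed, let $A=R/I$, and let $r$ be the least integer
with $(xy)^r\in I$. Then
\[
\en(\gr_{xy}A)\ \leq\ rd-\frac{r^2(r^2-1)}{3}.
\]
\end{proposition}

\begin{proof}
Let $S=R/(xy)$. We have $\gr_{xy}A=\bigoplus_{j=0}^{r-1}S/\fa_j$, where $\fa_j$
is spanned by the monomials $u$ of $S$ with $(xy)^ju\in I$. These ideals
increase with $j$, and $\Hom(S/\fa_k,S/\fa_j)=(\fa_j:\fa_k)/\fa_j$. Hence
\begin{equation} \label{colons}
\en(\gr_{xy}A)=rd-\sum_{j=0}^{r-1}\ \sum_{i=1}^{r-1-j}\dim S/(\fa_j:\fa_{j+i}).
\end{equation}
Fix $j$, put $n=r-1-j$, and let $1\leq i\leq n$. We exhibit two disjoint sets of
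monomials outside $\fa_j:\fa_{j+i}$.

First, let $z^e$ be the least power of $z$ in $\fa_{j+i}$. Then $e\geq1$ and
$(j+i,j+i,e-1)\in\Omega$. By (\ref{moves}), $(j,j+b,e+c)\in\Omega$ whenever
$b,c\geq0$ and $b+c\leq2i-1$. For these values $y^bz^c\cdot z^e\notin\fa_j$.
Keeping only those with $b\geq1$, we get $i(2i-1)$ monomials $y^bz^c$ outside
$\fa_j:\fa_{j+i}$.

Second, let $\Lambda=\{(a,c)\in\NN^2:(j+a,j,c)\in\Omega\}$, which records the
monomials $x^az^c$ outside $\fa_j$. Since $(j+n,j+n,0)\in\Omega$, the moves
(\ref{moves}) show that $\Lambda$ satisfies the hypotheses of Lemma
\ref{diagram}. Suppose that $(a,c)\notin\Lambda$ and $a,c\geq i$. The second
move shows that $(j+a,j+i,c-i)\notin\Omega$, that is,
$x^{a-i}z^{c-i}\in\fa_{j+i}$. Consequently $x^{v_1}z^{v_2}\notin\fa_j:\fa_{j+i}$
for every $(v_1,v_2)\in\Phi_i$.

By Lemma \ref{diagram}, the inner sum in (\ref{colons}) is therefore at least
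\[
\sum_{i=1}^n\bigl(i(2i-1)+i(2i+1)\bigr)=\sum_{i=1}^n4i^2.
\]
Summing over $j$ gives $4\sum_{i=1}^{r-1}(r-i)i^2=r^2(r^2-1)/3$.
\end{proof}

We can now prove our first main result.

\begin{theorem} \label{dimension theorem}
For every $d\geq1$ we have
\[
\left(\frac{3d}{4}\right)^{4/3}-5d\ \leq\ \dim H^d\ \leq\
\left(\frac{3d}{4}\right)^{4/3}+3d.
\]
\end{theorem}

\begin{proof}
Let $Z$ be a component of $H^d$. It is stable under $\GL_3$, so along with any
ideal it contains the ideal of its forms of highest degree. Thus the members of
$Z$ supported at the origin form a non-empty projective variety stable under
$\GL_3$. By the Borel fixed point theorem, $Z$ contains a Borel-fixed ideal $I$.
Corollary \ref{two planes} and Proposition \ref{borel} give
\[
\dim Z\ \leq\ 2d+\frac{r^2}{3}+\left(rd-\frac{r^4}{3}\right).
\]
The monomials $x^ay^b$ with $a,b<r$ are not in $I$, so $r^2\leq d$. The maximum
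of $rd-r^4/3$ over real $r\geq0$ is $(3d/4)^{4/3}$. This proves the upper bound.

The lower bound is Iarrobino's construction \cite{iarrobino72}. Let $k$ be
maximal with $\binom{k+2}{3}\leq d$, and put $N=\dim R_{k-1}=k(k+1)/2$. The
ideals $(V)+\mm^k$, where $V\subset R_{k-1}$ has dimension $\lfloor N/2\rfloor$,
have colength at most $d$ and form a family of dimension $\lfloor N^2/4\rfloor$.
Translating them and adding reduced points, we get
$\dim H^d\geq k^2(k+1)^2/16$. Since $6d<(k+2)^3$,
\[
\left(\frac{3d}{4}\right)^{4/3}-\dim H^d\ \leq\
\frac{(k+2)^4-k^2(k+1)^2}{16}\ \leq\ 5\binom{k+2}{3}\ \leq\ 5d. \qedhere
\]
\end{proof}

\begin{remark}
The theorem holds for the Hilbert scheme of $d$ points on any smooth
quasi-projective complex threefold. Indeed, if we stratify by the lengths at the
points of the support, the dimension of each stratum depends only on the
completed local rings of the threefold.
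\end{remark}

\begin{example}
For $I=\mm^{2r}$ the layers are $S/\mm^{2r-2j}S$ and
$\fa_j:\fa_{j+i}=\mm^{2i}S$, which has colength $4i^2$. So Proposition
\ref{borel} is an equality, and $\en(\gr_{xy}A)\sim r^4$. If we cut with the
linear form $x$ instead, the layers have an endomorphism ring of dimension
asymptotic to $2r^4$. This is why we use a quadric.
\end{example}


\section{Some observations on modules over the quadric cone} \label{cone section}

To identify a component we need a count with no error term. From now on we take
$q=xz-y^2$ and $Q=R/(q)$. We begin with a substitute for the theorem of Gelfand
and Ponomarev.

Let $V_0$ and $V_1$ be vector spaces of dimensions $n$ and $n'$. Consider the
variety of pairs of commuting nilpotent operators $\xi,\eta$ on $V_0\oplus V_1$
that map $V_0$ to $V_1$ and $V_1$ to $V_0$. This is Lusztig's nilpotent variety
for the graph with two vertices joined by two edges. By \cite{lusztig}, Theorem
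12.3, it has pure dimension $2nn'$.

\begin{proposition} \label{local count}
\begin{itemize}
\item[(a)] The $Q$-modules in $\Com_n$ supported at the origin form a set of
dimension at most $n^2$.
\item[(b)] Fix $\gamma\in\CC$ and a smooth point of the surface $q=\gamma$. The
modules over $R/(q-\gamma)$ in $\Com_n$ that are supported at this point and
have $\mu$ minimal generators form a set of dimension at most $n^2-\mu$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Identify $Q$ with the even part $\CC[\xi^2,\xi\eta,\eta^2]$ of
$\CC[\xi,\eta]$. If $N$ is one of our modules, then $\CC[\xi,\eta]\otimes_QN$
has even part $V_0=N$ and odd part $V_1=\xi V_0+\eta V_0$, of some dimension
$n'\leq2n$. So our set is covered by the images, for $0\leq n'\leq2n$, of the
open subsets of Lusztig's varieties where $V_1=\xi V_0+\eta V_0$. On such a
subset $\GL(V_1)$ acts freely, without changing the module $V_0$. Hence the
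image has dimension at most $2nn'-(n')^2\leq n^2$.

(b) We count by Jordan type, as in \cite{baranovsky}. After choosing local
coordinates, such a module is a pair of commuting nilpotent matrices $(X,Y)$.
The number $\nu$ of Jordan blocks of $X$ is the dimension of its cokernel, so
$\nu\geq\mu$. Modulo its radical, the centralizer of $X$ is a product of matrix
algebras whose sizes add up to $\nu$. Its nilpotent elements therefore have
codimension $\nu$ in it. Thus the pairs with $X$ of a given Jordan type form a
set of dimension $n^2-\nu$.
\end{proof}

Our next goal is to construct a $Q$-module with as few endomorphisms as
possible. For the rest of the paper we fix integers $m$ and $p$ with
\[
m\geq82,\qquad 7m\leq p\leq m^2/4,
\]
and we put $t=m(m+1)-p$. We consider the Hilbert function
\begin{equation} \label{hf}
h_i=\binom{i+2}{2}\ \ (0\leq i\leq2m-2),\qquad h_{2m-1}=m(2m+1)-p,\qquad
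h_{2m}=t,
\end{equation}
with $h_i=0$ for $i>2m$. Its sum is
\[
d=\binom{2m+2}{3}+m(m+1)-2p.
\]

Let $F=\bigoplus_{j=0}^mQe_j$ with $\deg e_j=2j$. One should think of $e_j$ as
$q^j$; in particular $\dim F_i=\dim R_i$ for $i\leq2m$. Setting
$(x,y,z)=(1,\tau,\tau^2)$, we identify $Q_i$ with the polynomials in $\tau$ of
degree at most $2i$. Then each $F_i$ has a basis of monomials $\tau^ne_j$. The
{\em leading monomial} of a non-zero element is found by taking first the
smallest $j$ and then the largest $n$. This is compatible with multiplication
by monomials of $Q$.

For $1\leq j\leq m-1$ let $\bar\jmath\in\{0,1\}$ be the residue of $j$ modulo
$2$, and define elements of $F_{2m-1}$ by
\begin{equation} \label{binomials}
u_{j,i}=\tau^{7(i+7\bar\jmath)}e_{\lfloor j/2\rfloor}+\tau^ie_j .
\end{equation}
Here $0\leq i\leq6$ if $j\leq m-2$, and $0\leq i\leq2$ if $j=m-1$. This makes
sense because the coefficient of $e_j$ in $F_{2m-1}$ may have degree up to
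$4(m-j)-2$, and $91\leq2m$. These $7m-11$ elements have distinct leading
monomials, with exponents divisible by $7$. There are at least
$m(2m+1)/7\geq p$ monomials in $F_{2m-1}$ with exponent divisible by $7$. Adding
some of the unused ones, we obtain $p$ elements with distinct leading monomials
of this kind. Let $U\subset F_{2m-1}$ be their span.

The $3p$ products of these elements with $x,y,z$ again have distinct leading
monomials. Hence $\dim Q_1U=3p$, and
\begin{equation} \label{residues}
\hbox{every non-zero element of $Q_1U$ has leading exponent}\equiv0,1,2\pmod7.
\end{equation}
Let $V\subset F_{2m}$ be a general subspace of codimension $t$ containing
$Q_1U$. Note that $\dim V/Q_1U=(m+1)^2-2p>0$. We define
\[
M=F/(U\oplus V\oplus F_{>2m}).
\]
This is a graded $Q$-module with Hilbert function (\ref{hf}).

\begin{lemma} \label{generic}
\begin{itemize}
\item[(a)] $M$ is generated by $e_0,\dots,e_{m-1}$.
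\item[(b)] Let $1\leq j\leq m-2$ and $0\neq v\in M_{2j+1}$. The products of $v$
with $1,\tau,\dots,\tau^6\in Q_{2m-2j-1}$ span a subspace of $M_{2m}$ of
dimension at least $2$.
\item[(c)] The socle of $M$ is $M_{2m}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) holds because $V$ is general and larger than $Q_1U$, so it contains an
element involving $e_m$. For the rest, we regard $V/Q_1U$ as the kernel of a
general linear map $\pi:F_{2m}/Q_1U\rightarrow\CC^t$. Our bounds on $p$ give
\[
3(t-1)\geq m(2m+1)=\dim F_{2m-1},\qquad t>3p+1.
\]

(b) Here $M_{2j+1}=F_{2j+1}$. The seven products have consecutive leading
exponents, so by (\ref{residues}) four of them are independent modulo $Q_1U$.
The maps $\pi$ of rank at most $1$ on their span have codimension $3(t-1)$. This
exceeds $\dim{\mathbb P}(F_{2j+1})$, so a general $\pi$ works for all $v$ at
once.

(c) Since $F$ is torsion free, there is no socle in degree less than $2m-2$.
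There is none in degree $2m-2$, because the leading exponents of $xv$ and $yv$
cannot both be divisible by $7$.

Now let $v\in F_{2m-1}\setminus U$, and let $\rho(v)$ be the dimension of the
image of $Q_1v$ in $F_{2m}/Q_1U$. We claim that $\rho(v)\geq1$. Subtracting an
element of $U$, we may assume that the leading monomial $\tau^ne_j$ of $v$ is
not a leading monomial of $U$. If $Q_1v\subset Q_1U$, then (\ref{residues})
applies to $n$, $n+1$ and $n+2$, so $7$ divides $n$. But the leading monomials
of $Q_1U$ with exponent divisible by $7$ are those of $xU$, a contradiction.

For a given $v$, the condition $\pi(Q_1v)=0$ has codimension $t\rho(v)$. Since
$3t>\dim{\mathbb P}(F_{2m-1})$, a general $\pi$ satisfies it for no $v$ with
$\rho(v)=3$. If $\rho(v)\leq2$, then $Lv\in Q_1U$ for some non-zero linear form
$L$. Multiplication by $L$ is injective, so such $v$ form a subset of
${\mathbb P}(F_{2m-1})$ of dimension at most $2+(3p-1)<t$. A general $\pi$
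therefore satisfies the condition for none of these either.
\end{proof}

\begin{proposition} \label{homs}
Put $E=4+\sum_i\lfloor i/2\rfloor h_i$.
\begin{itemize}
\item[(a)] We have $\en(M)=E\geq3d-76$.
\item[(b)] If $0\neq s\in M_{2m}$, then $\hom(M,M/\CC s)\leq E-m+3$.
\item[(c)] If $N\subset M$ is a submodule of colength $\ell>0$, then
$\hom(M,N)\leq E-3\ell+79$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $N$ be any graded $Q$-module concentrated in degrees $0,\dots,2m$. The
relations of $M$ have degree at least $2m-1$, so every map $F\rightarrow N$ of
degree at least $2$ factors through $M$. Hence
\begin{equation} \label{high degree}
\dim\Hom(M,N)_{\geq2}=\sum_j\dim N_{\geq2j+2}=\sum_i\lfloor i/2\rfloor\dim N_i.
\end{equation}

Now let $s\in M_{2m}$, allowing $s=0$, and let $\phi:M\rightarrow M/\CC s$ have
degree $1$. Since $M_1=Q_1e_0$, we can subtract multiplication by a linear form
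and assume that $\phi(e_0)=0$. Suppose that $\phi$ kills $e_0,\dots,e_{j-1}$,
where $1\leq j\leq m-1$. Applying $\phi$ to the relations (\ref{binomials})
shows that the products $\tau^i\phi(e_j)$ lie in $\CC s$. If $j\leq m-2$, then
$\phi(e_j)=0$ by Lemma \ref{generic}(b). By induction, $\phi$ is determined by
$v=\phi(e_{m-1})\in M_{2m-1}$, and $Q_1v\subset\CC s$. By Lemma
\ref{generic}(c), such $v$ form a space of dimension at most $3$, and $v=0$ if
$s=0$. Thus $\End(M)_1=Q_1$, and $\dim\Hom(M,M/\CC s)_1\leq6$.

Next we show, by descending induction on the degree, that a homogeneous map
$\phi:M\rightarrow M/\CC s$ of degree at most $0$ with $\phi(e_0)=0$ is zero.
Since $\mm s=0$, for each linear form $L$ the product $L\phi$ is a well-defined
endomorphism of $M$. It has degree one higher and kills $e_0$, so it vanishes.
Therefore $\phi(e_j)$ lies in the socle for $j<m$, and so it is zero by Lemma
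\ref{generic}(c). By Lemma \ref{generic}(a), $\phi=0$. It follows that
$\Hom(M,M/\CC s)_{\leq0}$ is spanned by the natural projection. Together with
(\ref{high degree}), this gives $\en(M)=E$ and part (b).

For (c), the submodules of colength $\ell$ that violate the inequality form a
closed subset of a Grassmannian. It is stable under the torus that defines the
grading, so it is enough to treat graded $N$. The identity of $M$ does not map
into $N$, so $\dim\Hom(M,N)_{\leq1}\leq3$. Also
\[
\sum_i\bigl(3-\lfloor i/2\rfloor\bigr)_+h_i=3\cdot4+2\cdot16+36=80,
\]
so $\sum_i\lfloor i/2\rfloor\dim(M/N)_i\geq3\ell-80$. Now (c) follows from
(\ref{high degree}). Taking $N=0$ in the last inequality gives $E\geq3d-76$.
\end{proof}


\section{Ideals of general forms and non-smoothable components}
\label{component section}

We keep $m$, $p$, $t$ and $d$ as in the last section. Let $G\subset H^d$ be the
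set of ideals
\begin{equation} \label{family}
I=(f_1+g_1,\dots,f_p+g_p)+(W)+\mm^{2m+1}.
\end{equation}
Here the $f_i\in R_{2m-1}$ are such that the $3p$ forms $xf_i,yf_i,zf_i$ are
linearly independent, $W\subset R_{2m}$ is a subspace of codimension $t$
containing these forms, and the $g_i\in R_{2m}$ are arbitrary. These are 2-step
ideals without linear syzygies, in the language of \cite{GGGL}, and their
Hilbert function is (\ref{hf}).

\begin{lemma} \label{degeneration}
The set $G$ is non-empty, and $M$ is a limit in $\Com_d$ of modules $R/I$ with
$I\in G$.
\end{lemma}

\begin{proof}
Choose a graded linear section $f\mapsto\tilde f$ of $R\rightarrow Q$. For
$\epsilon\neq0$, the rule $fe_j\mapsto\tilde f\,(q/\epsilon)^j$ defines a graded
linear isomorphism $F/F_{>2m}\rightarrow R/\mm^{2m+1}$. Use it to transport the
$R$-module structure to $F/F_{>2m}$, and write $\ast_\epsilon$ for the result.
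If $L$ is linear, then $L\tilde f=\widetilde{Lf}+\sum_{i\geq1}\tilde b_iq^i$ for
suitable $b_i\in Q$, so
\[
L\ast_\epsilon fe_j=Lfe_j+\sum_{i\geq1}\epsilon^ib_ie_{j+i}.
\]
Thus $\ast_\epsilon$ extends to $\epsilon=0$, where it is the original
structure.

Write $V=Q_1U\oplus V'$. For $\epsilon$ near $0$, the space
$R_1\ast_\epsilon U$ still has dimension $3p$ and meets $V'$ trivially. The
quotients of $F/F_{>2m}$ by $U\oplus(R_1\ast_\epsilon U)\oplus V'$ then form a
family of modules of length $d$. It gives $M$ for $\epsilon=0$, and a module
$R/I$ with $I\in G$ for $\epsilon\neq0$.
\end{proof}

An ideal in $G$ is the same as the span of the $f_i$, the subspace $W$, and a
linear map from that span to $R_{2m}/W$. So $G$ is irreducible and, as in
\cite{GGGL},
\begin{align*}
\dim G&=p\bigl(m(2m+1)-p\bigr)+\bigl((m+1)^2-2p\bigr)t+pt\\
&=m(m+1)^3-(2m+1)p.
\end{align*}
On the other hand, $\dim R_{2j}+\dim R_{2j+1}=4(j+1)^2$, and so
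\[
d+E-4=\sum_i\bigl(\lfloor i/2\rfloor+1\bigr)h_i=m^2(m+1)^2-mp+(m+1)t.
\]
The value of $t$ was chosen to make these two numbers agree:
\begin{equation} \label{match}
\dim G+3=d-1+E.
\end{equation}
Here is our second main result.

\begin{theorem} \label{component theorem}
Let $m\geq82$, $7m\leq p\leq m^2/4$ and $d=\binom{2m+2}{3}+m(m+1)-2p$. Then the
translates of the ideals {\rm(\ref{family})} are dense in an irreducible
component of $H^d$. This component is elementary, and its dimension is
\[
m(m+1)^3-(2m+1)p+3.
\]
\end{theorem}

\begin{proof}
The translates form an irreducible set of dimension $\dim G+3$. Let $Z$ be a
component of $H^d$ containing it. By (\ref{match}), we have to show that
$\dim Z\leq d-1+E$. By Lemma \ref{degeneration} we have $M\in\tilde Z$. Let $B$
and $M'$ be as in Proposition \ref{reduction}, for $q=xz-y^2$. It is enough to
prove that
\begin{equation} \label{goal}
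(\dim B-d^2)+\en(M')\ \leq\ E.
\end{equation}

The scalar $\gamma$ by which $q$ acts is a function on $B$ that vanishes at $M$.
Put $\delta=0$ if it vanishes identically, and $\delta=1$ otherwise. Decompose
$M'$ according to its support,
\[
M'=N_0\oplus N_1\oplus\dots\oplus N_k.
\]
Here $N_0$ is supported at the origin, and $N_1,\dots,N_k$ are non-zero and
supported at distinct smooth points of the surface $q=\gamma$. If $\delta=1$,
then $N_0=0$. Let $n_i$ be the length of $N_i$ and $\mu_i$ its minimal number
of generators. These numerical data are constant on a dense open subset of $B$.

The choice of $\gamma$ and of the support depends on at most $\delta+2k$
parameters, and the decomposition of $\CC^d$ depends on $d^2-\sum n_i^2$.
Applying Proposition \ref{local count} to each summand, we get
\begin{equation} \label{dim B}
\dim B-d^2\ \leq\ \delta+\sum_{i=1}^k(2-\mu_i).
\end{equation}

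Suppose first that $\delta=1$ and that all $\mu_i\leq2$. Then
$2-\mu_i+\en(N_i)\leq2-\mu_i+\mu_in_i\leq2n_i$. So the left side of (\ref{goal})
is at most $2d+1$, which is at most $E$ by Proposition \ref{homs}(a).

In every other situation, the right side of (\ref{dim B}) is at most the number
of cyclic modules among $N_1,\dots,N_k$. Let $C$ be the sum of these cyclic
modules, let $\ell$ be its length, and write $M'=M''\oplus C$, where $M''$ is
the sum of the remaining summands. Then $\dim B-d^2\leq\ell$, and it remains to
show that
\[
\en(M')\leq E-\ell.
\]
For $\ell=0$ this is semicontinuity. Otherwise we specialize $M'$ to $M$ along
a curve in $B$. Since Grassmannians are complete, a submodule of $M'$ can be
specialized along with it.

\medskip

\noindent{\bf Case 1.} Suppose that $1\leq\ell\leq78$. Choose a submodule
$K\subset C$ of length one. Then $\hom(M',K)=1$, so
$\en(M')\leq\hom(M',M'/K)+1$. The limit of $K$ is spanned by a socle element $s$
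of $M$. By semicontinuity, Lemma \ref{generic}(c) and Proposition \ref{homs}(b),
\[
\en(M')\ \leq\ \hom(M,M/\CC s)+1\ \leq\ E-m+4\ \leq\ E-78.
\]

\medskip

\noindent{\bf Case 2.} Suppose that $\ell\geq79$. The modules $M''$ and $C$ have
disjoint supports and $\en(C)=\ell$, so $\en(M')=\hom(M',M'')+\ell$. The limit
of $M''$ is a submodule $N\subset M$ of colength $\ell$. By semicontinuity and
Proposition \ref{homs}(c),
\[
\en(M')\ \leq\ \hom(M,N)+\ell\ \leq\ E-2\ell+79\ \leq\ E-\ell.
\]

\medskip

This proves (\ref{goal}), so the translates of $G$ are dense in $Z$. Being
supported at a single point is a closed condition, so $Z$ is elementary.
\end{proof}

\begin{remark}
For general $I\in G$, the ideal of the tangent cone is generated by
$\mm^{2m+1}$, by $p$ general forms of degree $2m-1$, and by $(m+1)^2-2p$ general
forms of degree $2m$. Anick \cite{anick} proved that general forms in three
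variables have the Hilbert function predicted by Fr\"oberg. Since
\[
6p+3\bigl((m+1)^2-2p\bigr)=3(m+1)^2>\dim R_{2m+1},
\]
the power of $\mm$ is redundant. So the tangent cone is defined by an ideal of
general forms of the kind studied in \cite{MMR}.
\end{remark}

\begin{example}
The smallest value of $d$ in Theorem \ref{component theorem} occurs for $m=82$
and $p=1681$. Here we have $1681$ forms of degree $163$ and $3527$ forms of
degree $164$. We get an elementary component of $H^{752104}$ of dimension
$46609172$.
\end{example}

Combining our two theorems gives a statement for all large $d$.

\begin{corollary}
For every $n\geq752104$ there is a non-smoothable component of $H^n$ whose
general member is the disjoint union of reduced points and a translate of a
scheme {\rm(\ref{family})}. It can be chosen to have dimension
$\dim H^n-O(n)$.
\end{corollary}

\begin{proof}
Take $p=\lfloor m^2/4\rfloor$, with $m\geq82$ maximal such that the
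corresponding $d$ is at most $n$. Near a disjoint union, the Hilbert scheme is
\'etale locally the product of the Hilbert schemes of the pieces. So adding
$n-d$ general points to the component of Theorem \ref{component theorem} gives
a component of $H^n$. Its general member is not reduced, so it is not the
smoothable one. We have $n=\frac43m^3+O(m^2)$ and $n-d=O(m^2)$, so its dimension
is $m^4+O(m^3)=(3n/4)^{4/3}+O(n)$. Now apply Theorem \ref{dimension theorem}.
\end{proof}

\begin{remark}
We have not tried to optimize the bounds on $m$ and $p$. Some generators of
degree $2m-1$ are essential to our argument, however, since the relations
(\ref{binomials}) are what remove the unwanted endomorphisms of degree $1$. In
particular, we do not decide whether Iarrobino's families of length $78$ and
$96$ are components (cf.\ \cite{problems}).
\end{remark}

\begin{question}
Is $\dim H^d=(3d/4)^{4/3}+O(d^{2/3})$? The components of Theorem
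\ref{component theorem} have dimension of this form.
\end{question}


\end{document}
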